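\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fj}{\mathfrak j}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Aut}{Aut}
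\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}

\title{Samelson transversals and the converse of the Bochner--Montgomery theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complex Lie group with finitely many connected
components is the full automorphism group of a compact connected
complex manifold. The group need not be algebraic, linear or
unimodular. In particular, every finite-dimensional complex Lie
algebra is the algebra of all holomorphic vector fields on a compact
complex manifold. The proof starts from a compact arithmetic quotient,
which can be viewed as a transversal to the orbits of a non-abelian
Samelson group, like the transversals in Seade's non-abelian LVM
construction. The normalizer of the Samelson group supplies the required
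automorphisms. The others are removed by blowing up a flat bundle of
abelian varieties over the transversal.
\end{abstract}

\maketitle

\section{Introduction}

Bochner and Montgomery \cite{BoMo} proved in 1947 that the automorphism
group $\Aut(X)$ of a compact complex manifold is a complex Lie group,
whose Lie algebra consists of the holomorphic vector fields on $X$.
Their theorem does not say which groups occur. For K\"ahler manifolds
there is a strong restriction, due to Fujiki \cite{Fujiki} and
Lieberman \cite{Lieberman}: the identity component $\Aut^0(X)$ is an
extension of a compact complex torus by a linear algebraic group.

For algebraic groups the realization problem has been studied in
depth. Every finite group is the automorphism group of a compact
Riemann surface \cite{Greenberg}. Brion \cite{Brion} realized every
connected algebraic group as $\Aut^0$ of a projective manifold, and
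Florence \cite{Florence} realized every linear algebraic group as the
full automorphism group of one. By a theorem of Lombardo and Maffei
\cite{LM}, an abelian variety is the full automorphism group of a
projective manifold exactly when it has finitely many group
automorphisms. Further groups appear on special non-K\"ahler manifolds,
such as Hopf manifolds and the parallelizable manifolds of Wang
\cite{Wang-par}. If compactness is dropped, every connected real Lie
group occurs, by a theorem of Winkelmann \cite{Winkelmann}.

This leaves the question of whether compactness alone restricts
$\Aut^0(X)$. As far as we know, it has been open even at the level of
Lie algebras. Two small groups show the difficulties. The first is the
quotient of the complex Heisenberg group by an infinite cyclic central
subgroup. It has no faithful representation, and it is not evident
that it acts effectively on any compact complex manifold. The second is
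$\C\ltimes\C^2$, where $t$ acts by $(e^t,e^{\theta t})$ and
$\theta\notin\Q$. It acts on $\mathbb P^2$, but every subvariety which
it preserves is also preserved by its Zariski closure, a larger group.

Part of our construction resembles Seade's extension \cite{Seade} of the LVM
construction \cite{LdMV,Meersseman} to non-abelian groups. There a
complex subgroup $Q$, complementary to a compact real form as in the
work of Samelson \cite{Sam} and Wang \cite{Wang}, acts with a compact
global transversal. The transversal inherits a complex structure, and
the normalizer of $Q$ acts on it. In \cite[Theorem~C]{Seade} the
connected automorphism groups of a family of such manifolds are
computed as quotients of normalizers by $Q$. Since $Q$ need not be
algebraic, neither need these groups.

In our setting the real form is a
non-compact one, divided by a cocompact lattice. Compactness then comes
from arithmetic rather than from a moment map. In return the normalizer
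becomes large enough to contain a covering group of any prescribed
group.

\begin{theoremA}
Let $G$ be a complex Lie group with finitely many connected components.
There is a compact connected complex manifold $X$ such that
$\Aut(X)\cong G$ as complex Lie groups. Moreover $G$ acts on $X$ with
discrete stabilizers.
\end{theoremA}

This is Theorem~\ref{thm:main}. Together with the theorem of Bochner
and Montgomery and Lie's third theorem, it gives a classification.

\begin{corollaryB}
The groups $\Aut^0(X)$, for $X$ a compact connected complex manifold,
are exactly the connected complex Lie groups. The Lie algebras
$H^0(X,TX)$ are exactly the finite-dimensional complex Lie algebras.
\end{corollaryB}

The proof has three steps. We first write $G=\widehat G/\Delta$, where
$\widehat G$ is a group of block triangular affine maps and $\Delta$ is,
up to finite index, a group of translations. We then let $\widehat G$
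act on a compact transversal $F$, on which these translations act
trivially. Finally we form a flat bundle of abelian varieties over
$F$. The normal bundle of its zero section carries a representation of
$\widehat G$, and blowing up inside the projectivized normal bundle
imposes the algebraic equations of the image. The remaining equations
have the form $\chi=e^t$, and they are imposed by the monodromy.

Several ingredients have precedents. The description of linear groups
by algebraic and exponential equations goes back to Hochschild and
Mostow \cite{HM}. Blowing up invariant subvarieties to remove
automorphisms is the method of \cite{Brion,Florence}. Torus bundles
whose monodromy is a real quadratic unit occur among Nakamura's
solvmanifolds \cite{Nakamura}.

Section~\ref{sec:prelim} collects the preliminary lemmas.
Section~\ref{sec:transversal} constructs the transversals, and
Section~\ref{sec:affine} puts $G$ in affine form. The manifold $X$ is
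defined in Section~\ref{sec:manifold}, and its automorphism group is
computed in Section~\ref{sec:aut}. Section~\ref{sec:examples} contains
examples and a question.

Homomorphisms and representations of complex Lie groups are always
holomorphic. A complex Lie group is \emph{linear} if it has an injective
finite-dimensional representation. We write $J^0$ for the identity
component of a group $J$, and $J^{\ab}$ for its abelianization. A
\emph{lattice} is a discrete cocompact subgroup.

\section{Preliminaries}\label{sec:prelim}

\subsection{Samelson groups and their normalizers}

\begin{definition}
Let $R$ be a closed real subgroup of a complex Lie group $S$. A
\emph{Samelson group} for $R$ is a closed complex subgroup $Q\subset S$
for which multiplication $Q\times R\to S$ is a diffeomorphism.
\end{definition}

For a compact real form this is the notion used in \cite{Seade}. The
complex structure in the next lemma is the transverse structure of
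Haefliger; compare \cite[\S2.3]{Seade}.

\begin{lemma}\label{lem:transversal}
Let $Q$ be a Samelson group for $R$, and let $\Gamma\subset R$ be a
lattice. Then $R/\Gamma$ is a compact global transversal to the
$Q$-orbits in $S/\Gamma$. It is a complex manifold on which the
normalizer of $Q$ acts holomorphically. The elements of $R$ which
normalize $Q$ act by left translations.
\end{lemma}

\begin{proof}
We have $S/\Gamma\cong Q\times R/\Gamma$, and $R\to Q\backslash S$ is a
diffeomorphism commuting with right translations by $\Gamma$. The
normalizer acts on the complex manifold $Q\backslash S$ by
$p\cdot Qg=Qpg$.
\end{proof}

\subsection{Linear groups}

We shall use the following standard facts.
\begin{enumerate}
\item[(L1)] A connected complex Lie subgroup of $GL(k,\C)$ has the same
commutator subgroup as its Zariski closure \cite[\S7]{Borel}.
\item[(L2)] Every finite-dimensional complex Lie algebra $\fj$ has a
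faithful finite-dimensional representation in which its centre acts
nilpotently. The ideal $[\fj,\fj]\cap\rad\fj$ acts nilpotently in every
finite-dimensional representation \cite[Ch.~I, \S\S5, 7]{Bourbaki}.
\item[(L3)] A connected complex semisimple group is linear and has
finite centre \cite{Hochschild}.
\item[(L4)] A Lie group with finitely many components has a finite
subgroup meeting every component. Indeed, it has a compact subgroup
meeting every component \cite[Ch.~XV]{Hochschild}, and the compact case
is in \cite[Ch.~6]{HofMor}.
\end{enumerate}

\begin{lemma}\label{lem:exp}
Let $J$ be a connected complex Lie group, and let $\rho$ be an
injective homomorphism from $J$ to a linear algebraic group $B$.
\begin{enumerate}
\item $[J,J]$ is closed, and $J^{\ab}\cong\C^k\times(\C^*)^l$.
\item There is a homomorphism $a=(a_1,\ldots,a_r):J\to\C^r$ with the
following property. A point $(h,t,\chi)$ of the Zariski closure of
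$$
\{(\rho(g),a(g),e^{a(g)}):g\in J\}\subset B\times\C^r\times(\C^*)^r
$$
belongs to this subgroup as soon as $\chi_j=e^{t_j}$ for all $j$. The
property persists when further homomorphisms $J\to\C$ are added to the
list.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\overline J$ be the Zariski closure of $\rho(J)$. By (L1),
$[J,J]$ is the preimage of $[\overline J,\overline J]$. So it is
closed, and $J^{\ab}$ injects into
$\overline J{}^{\ab}\cong\C^p\times(\C^*)^q$. The period group of
$J^{\ab}$ is then a subgroup of $2\pi i\Z^q$, and any basis of it is
linearly independent over $\C$.

(2) On the factor $\C^k$, the map to $\C^p\times(\C^*)^q$ has the form
$(a_1,\ldots,a_p,e^{a_{p+1}},\ldots,e^{a_{p+q}})$ with $a_j$ linear.
Regard the $a_j$ as homomorphisms on $J$, and take any list beginning
with them. The image $T_0$ of $(\C^*)^l$ is an algebraic torus. The
conditions
$$
h\in\overline J,\qquad t\in a(J),\qquad
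h^{\ab}\in(t_1,\ldots,t_p,\chi_{p+1},\ldots,\chi_{p+q})\cdot T_0
$$
are algebraic, since $a(J)$ is a linear subspace. Hence they hold on
the Zariski closure.

Suppose that $\chi=e^t$. Multiplying by an element of the subgroup, we
may assume that $t=0$ and $\chi=1$. Then $h^{\ab}\in T_0$. By (L1),
$h=\rho(g)$ for some $g$ whose class in $J^{\ab}$ lies in $(\C^*)^l$.
Every homomorphism $J\to\C$ vanishes at such a $g$.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $H\subset GL(U)$ be an algebraic subgroup, and suppose that
$d=\dim U>\dim H+1$. There is a proper closed algebraic cone
$\mathcal Z\subset\End U$, spanning $\End U$, whose linear symmetries
are exactly the maps $m\mapsto mh^{-1}$ with $h\in\C^*H$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be a general set of $d+3$ lines in $U$. Any $d$ of them
are independent. No non-trivial projectivity preserves $\mathcal X$.
Indeed, if it sent $x_i$ to $x_j\neq x_i$, it would be determined by
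its values on the other $d+1$ lines, and $x_j$ would be one of finitely
many lines determined by $\mathcal X\setminus\{x_j\}$. Put
$$
\mathcal Z=\overline{\C^*H}\ \cup\bigcup_{x\in\mathcal X}\Hom(U,x).
$$
This cone is proper, spans $\End U$, and has the stated symmetries.

The components of $\overline{\C^*H}$ have dimension less than $d$ and
contain invertible matrices. So a linear symmetry $\sigma$ of
$\mathcal Z$ preserves $\overline{\C^*H}$ and permutes the spaces
$\Hom(U,x)$. Choose $k\in GL(U)$ which moves $d+1$ of the lines as
$\sigma$ does. Then $m\mapsto k^{-1}\sigma(m)$ preserves $\Hom(U,x)$
for $d+1$ lines in general position, and hence is a right
multiplication. Thus $\sigma(m)=kmh^{-1}$. Now $k$ permutes
$\mathcal X$, so it is a scalar, which we absorb into $h$. Finally
$h^{-1}=\sigma(1)$ lies in $\overline{\C^*H}\cap GL(U)=\C^*H$.
\end{proof}

\subsection{Lattices and units}

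\begin{lemma}\label{lem:lattice}
Let $D$ be a discrete subgroup of a complex vector space $V_1$, whose
complex span $\fc$ is a proper subspace. Put $C=\fc/D$.
\begin{enumerate}
\item There is a lattice $\Lambda_1\subset V_1$ with
$\Lambda_1\cap\fc=D$ and $\Hom(V_1/\Lambda_1,C)=0$.
\item There are units $\varepsilon,\varepsilon'>1$ in two different
real quadratic fields, both congruent to $1$ modulo $3$, such that
$\Hom(\C^*/\varepsilon^\Z,C)=\Hom(\C^*/\varepsilon'^{\Z},C)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $e=\dim_\C V_1/\fc$ and
$k=\dim_\R V_1-\operatorname{rank}D$, so that $k\geq2e>e$. For almost
every $(\lambda_1,\ldots,\lambda_k)\in V_1^k$, the group
$\Lambda_1=D+\sum\Z\lambda_j$ is a lattice, $\Lambda_1\cap\fc=D$, and any
$e$ of the $\lambda_j$ form a basis modulo $\fc$.

A non-zero homomorphism $V_1/\Lambda_1\to C$ gives a non-zero additive
map $\beta:D\oplus\Z^k\to D$ which extends complex linearly to $V_1$.
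Fix one of the countably many non-zero maps $\beta$. Choose $e$ indices
such that $\beta$ is non-zero on $D$ or on one of the corresponding
generators. These data determine the linear extension, if it exists,
and it is non-zero. Each remaining $\lambda_j$ must therefore lie in a
proper affine subspace. By Fubini's theorem this happens on a set of
measure zero.

(2) The elliptic subgroups of $C$ generate a compact torus isogenous to
a product of elliptic curves. So only finitely many isogeny classes
must be avoided. In each real quadratic field choose a unit
$\varepsilon>1$ congruent to $1$ modulo $3$. The curve
$\C^*/\varepsilon^\Z$ has period $iy$, with $y=(\log\varepsilon)/2\pi$,
and $y/y'\notin\Q$ for different fields. If two of these curves are
isogenous, then $iy'=(aiy+b)/(ciy+d)$ with integer coefficients. This
gives $a=d=0$ and $yy'\in\Q$. Hence each isogeny class contains at most
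two of the curves, and all but finitely many fields will do.
\end{proof}

\section{Samelson transversals}\label{sec:transversal}

Let $M$ be the algebra of complex $n\times n$ matrices. There is a
central division algebra $\mathbb D$ of degree $n$ over $\Q(i)$, and
$\mathbb D\otimes_\Q\R\cong M$. Let $O\subset\mathbb D$ be an order; it
is a lattice in $M$. The group $O^1=O\cap SL(n,\C)$ of units of reduced
norm one is a cocompact discrete subgroup of $SL(n,\C)$, by the
compactness criterion for arithmetic groups \cite{BHC}.

Let $V$ be a complex vector space with a lattice $\Lambda$, and let
$\Lambda'\subset\C^q$ be a lattice. Let $\Phi$ be a finite group acting
complex linearly on $V$ and on $\C^q$, faithfully on $V$, and preserving
both lattices. Put
$$
W=M\oplus V\oplus\C^q,\qquad W_\Z=O\oplus\Lambda\oplus\Lambda' .
$$
Let $R$ be the group of real affine maps of $W$ of the form
\begin{equation}\label{eq:R}
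(x,v,\zeta)\longmapsto(sx+b,\ \varphi v+\ell(x)+c,\ \varphi\zeta+t),
\end{equation}
where $s\in SL(n,\C)$, $\varphi\in\Phi$, $(b,c,t)\in W$, and
$\ell:M\to V$ is \emph{real} linear. Let $P\subset R$ be the subgroup
on which $\ell$ is complex linear; it is a complex linear algebraic
group.

Let $\Gamma\subset R$ be the stabilizer of $W_\Z$. It is given by
$s\in O^1$, $\ell(O)\subset\Lambda$ and $(b,c,t)\in W_\Z$. Thus
$\Gamma$ is a lattice meeting every component of $R$. We write
$\Gamma_0=\Gamma\cap R^0$.

The real affine maps $W\to W$ form a complex vector space, through the
complex structure of the target, and $R$ is a closed complex
submanifold of it. For this structure
$R^0\cong SL(n,\C)\times\C^k$ for some $k$. In particular $R^0$ is
simply connected.

\begin{proposition}\label{prop:F}
The quotient $F=R/\Gamma=R^0/\Gamma_0$ is a compact connected complex
manifold. It is a global transversal to the orbits of a Samelson group
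normalized by $P$. Left translation defines a holomorphic action of $P$
on $R$ and on $F$, with discrete stabilizers.
\end{proposition}

\begin{proof}
Let $S$ be the complexification of $R$, acting on $W\otimes_\R\C$. Its
elements have the form \eqref{eq:R}, with $s$ in
$SL(n,\C)\times SL(n,\C)$ and with $b,\ell,c,t$ complexified. Define
$\pi:W\otimes_\R\C\to W$ by $\pi(w\otimes z)=zw$, and put
$$
Q=\{\sigma\in S:\ \pi\circ\sigma=\pi\}.
$$
The map $\sigma\mapsto\pi\circ\sigma|_W$ is a holomorphic map $S\to R$,
equal to the identity on $R$. A complex affine map on $W\otimes_\R\C$ is
determined by its restriction to $W$. So $\sigma$ is sent to $g$ if
and only if $\pi\sigma=\pi g$, that is, $\sigma\in Qg$. Hence $Q$ is a
Samelson group for $R$, and the transverse complex structure is the one
described above. For $p\in P$ we have $\pi p=p\pi$, so $p$ normalizes
$Q$. Now apply Lemma~\ref{lem:transversal}. The action is also
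holomorphic in $p$, being composition with a complex affine map. The
stabilizer of $g\Gamma$ is the discrete group $P\cap g\Gamma g^{-1}$.
\end{proof}

\begin{remark}
The function $\|\bar\sigma\sigma^{-1}-1\|^2$ descends to $S/\Gamma$, and
$F$ is the set of its absolute minima on the $Q$-orbits. It takes the
place of the norm in the LVM construction. What matters below is that
the torus $V/\Lambda$ is arbitrary: no compatibility with $\Q(i)$ is
required, because $\ell$ is only real linear.
\end{remark}

\begin{lemma}\label{lem:maps}
\begin{enumerate}
\item Only countably many elliptic curves, up to isomorphism, have a
non-constant holomorphic map to $F$.
\item Let $n\geq2$, and let $C$ be a connected abelian complex Lie
group with $\Hom(V/\Lambda,C)=\Hom(\C^q/\Lambda',C)=0$. Then every
holomorphic map $F\to C$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Forgetting $\ell$ and $c$ gives a holomorphic submersion
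$F\to L/\Gamma_L$, where $L=(SL(n,\C)\ltimes M)\times\C^q$ is a complex
matrix group and $\Gamma_L=(O^1\ltimes O)\times\Lambda'$. Every fibre is
isomorphic to the torus $(V/\Lambda)^{2n^2+1}$. The base is compact and
parallelizable, so its holomorphic $1$-forms are the right-invariant
ones.

(1) A compact torus contains countably many elliptic subgroups, which
settles the case of maps into a fibre. Consider a non-constant map from
$\C/(\Z+\tau\Z)$ to $L/\Gamma_L$. Invariant forms pull back to constant
forms, so the map lifts to $z\mapsto g\exp(z\xi)$, with $\xi\neq0$ and
$\exp\xi,\exp\tau\xi\in\Gamma_L$. If $\xi$ has an eigenvalue $\mu\neq0$,
then $\mu$ and $\tau\mu$ are logarithms of eigenvalues of elements of
$\Gamma_L$. If $\xi$ is nilpotent, then $\xi$ and $\tau\xi$ are
determined by their exponentials. In both cases $\tau$ lies in a fixed
countable set.

(2) A holomorphic map from a compact torus to $C$ is a translate of a
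homomorphism. So our map is constant on the fibres and descends to
$L/\Gamma_L$. Its differential is a closed invariant form, and hence
vanishes on the derived algebra $\mathfrak{sl}(n,\C)\ltimes M$. The map
therefore descends to $\C^q/\Lambda'$, where it is constant.
\end{proof}

\section{The affine model}\label{sec:affine}

From now on $G$ is a complex Lie group with finitely many components.

\begin{proposition}\label{prop:affine}
We can write $G=\widehat G/\Delta$, where
$\widehat G=\widehat G^0\rtimes\Phi$ with $\Phi$ finite and $\Delta$ is a
discrete normal subgroup, in such a way that the following holds.
There are a faithful complex representation $V$ of $\Phi$, an invariant
lattice $\Lambda\subset V$, an integer $n\geq2$, and a faithful
holomorphic action of $\widehat G$ on $\C^n\oplus V$ by complex affine
maps
\begin{equation}\label{eq:affine}
(x,v)\longmapsto(sx+b,\ \varphi v+\ell(x)+c),
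\end{equation}
where $\varphi$ is the projection to $\Phi$, such that:
\begin{enumerate}
\item each $s$ lies in $SL(n,\C)$ and has $1$ as an eigenvalue;
\item $D=\{\delta\in\Delta:s(\delta)=1\}$ has finite index in $\Delta$,
and acts by translations by vectors of $V$;
\item the translations by the complex span $\fc$ of $D$ form a closed
normal subgroup of $\widehat G$;
\item $\Lambda\cap\fc=D$ and $\Hom(V/\Lambda,\fc/D)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the covering group.} By (L4) choose a finite subgroup
$\Phi\subset G$ meeting every component. Let $\widetilde G$ be the
universal cover of $G^0$, with centre $Z$, and let $\Pi\subset Z$ be
the fundamental group of $G^0$. It is finitely generated, and
$\widetilde G\rtimes\Phi\to G$ is a covering. By (L2) the exponential
map identifies the centre $\fz$ of the Lie algebra with $Z^0$. Put
$D=\Pi\cap\fz$.

The adjoint group $J=\widetilde G/Z$ is linear, with Lie algebra $\fj$
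and universal cover $\widetilde J=\widetilde G/\fz$. Let $J_s$ be the
simply connected group with Lie algebra $\fj/\rad\fj$, and consider the
natural surjection
$$
(\alpha,\beta):\widetilde J\longrightarrow\fj^{\ab}\times J_s .
$$
Its target is simply connected. So its kernel is the connected subgroup
with Lie algebra $[\fj,\fj]\cap\rad\fj$, which injects into $J$ by
(L2). Hence $(\alpha,\beta)$ is injective on $Z/\fz$. Moreover
$\alpha(Z/\fz)$ lies in the period group of $J^{\ab}$.

Choose a $\Phi$-invariant complement of $D\otimes\Q$ in
$\Pi\otimes\Q$. Let $\Pi_1$ consist of the $k$-th powers in its preimage
in $\Pi$, where $k\geq1$ annihilates the torsion of $\Pi$ and the
centre of $J_s$. Then $\Pi_1$ is free abelian and $\Phi$-invariant,
$\Pi_1\cap\fz$ is trivial, and $D\times\Pi_1$ has finite index in
$\Pi$. Also $\beta(\Pi_1)=1$, so $\alpha$ is injective on $\Pi_1$. By
Lemma~\ref{lem:exp}(1), $\alpha$ sends a basis of $\Pi_1$ to vectors
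which are independent over $\C$.

Put $\widehat G=(\widetilde G/\Pi_1)\rtimes\Phi$, and let $\Delta$ be
the kernel of $\widehat G\to G$. Then $\fz$ is a closed normal subgroup
of $\widehat G$, and $\Delta\cap\fz=D$ has finite index in $\Delta$. By
what precedes, the map
$$
\widehat G^0/\fz=\widetilde J/\Pi_1\longrightarrow
J\times\bigl(\fj^{\ab}/\alpha(\Pi_1)\bigr)\times J_s
$$
is injective, and the three factors are linear. Inducing a faithful
representation, we see that $\widehat G/\fz$ is linear.

\smallskip\noindent
\emph{Step 2: a coordinate along the centre.} Let $\rho$ be a
representation of $\widetilde G$ whose differential is faithful and
nilpotent on $\fz$. Let $B$ be the Zariski closure of its image. The
centre $Z(B)$ contains $\rho(Z)$. It is the product of a diagonalizable
group and a vector group, and $\rho$ embeds $\fz$ linearly in the
latter. So there is an algebraic homomorphism $\theta:Z(B)\to\fz$ with
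$\theta\rho=\mathrm{id}$ on $\fz$.

The principal $\fz$-bundle over $B/Z(B)$ associated with $\theta$ is
trivial, because the base is affine and $\fz$ is a vector group. This
gives a regular map $\psi_0:B\to\fz$ with
$\psi_0(bz)=\psi_0(b)+\theta(z)$ for $z\in Z(B)$. By the independence
established in Step~1, there is a linear map $\lambda:\fj^{\ab}\to\fz$
with $\lambda\alpha=\theta\rho$ on $\Pi_1$. Hence
$\psi=\psi_0\rho-\lambda\alpha$ descends to a holomorphic map
$\widehat G^0\to\fz$. It satisfies $\psi(gc)=\psi(g)+c$ for $c\in\fz$,
and its left translates span a finite-dimensional space.

\smallskip\noindent
\emph{Step 3: the action.} For $h\in\widehat G^0$ put
$\psi_h(g)=\psi(hg)-\psi(g)$. Then
\begin{equation}\label{eq:cocycle}
\psi_{hk}(g)=\psi_h(kg)+\psi_k(g).
\end{equation}
The constant $1$ and the components of the $\psi_h$ therefore span a
finite-dimensional space $\mathcal E$ of functions on
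$\widehat G^0/\fz$, invariant under left translations. The group acts
on the affine space $\mathbb A=\{x\in\mathcal E^*:x(1)=1\}$ by
$(hx)(f)=x(f(h\,\cdot))$. Let $V_1=\fz\oplus\C$. By \eqref{eq:cocycle},
$$
h\cdot(x,v)=(hx,\ v+x(\psi_h))
$$
is a holomorphic affine action on $\mathbb A\times V_1$. An element
$c\in\fz$ acts as the translation by $c$ of the second factor.

Choose $\Lambda_1\subset V_1$ as in Lemma~\ref{lem:lattice}(1), and put
$V=V_1^\Phi$, $\Lambda=\Lambda_1^\Phi$. Let $\widehat G$ act on
$\mathbb A^\Phi\times V$ by coinduction: $h\in\widehat G^0$ acts on the
factor indexed by $\varphi$ as $\varphi h\varphi^{-1}$, and $\Phi$
permutes the factors. This identifies $\fz$ with a subspace of $V$, by
$c\mapsto(\varphi c\varphi^{-1})_\varphi$. Since $D$ is $\Phi$-invariant,
(3) and (4) hold.

Finally choose an origin in $\mathbb A^\Phi$, and add three linear
summands to this space: a faithful representation of $\widehat G/\fz$,
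the inverse of the determinant of the resulting linear part, and a
trivial line. We obtain an action of the form \eqref{eq:affine} which
satisfies (1) and has $\ker s=\fz$. It is therefore faithful, and (2)
holds.
\end{proof}

\section{The manifold}\label{sec:manifold}

\subsection{The base}

Fix the data of Proposition~\ref{prop:affine}, and put $C=\fc/D$. Let
$\widehat G$ act on $M\oplus V$ by applying $x\mapsto sx+b$ to each
column of a matrix, and $\ell$ to its first column. This embeds
$\widehat G^0$ in the algebraic group $P_1$ of complex affine maps
$(x,v)\mapsto(sx+b,v+\ell(x)+c)$ of $M\oplus V$ with $s\in SL(n,\C)$.

Apply Lemma~\ref{lem:exp}(2) to the injection
$\widehat G^0/\fc\to P_1/\fc$. Add to the list the conjugates under
$\Phi$ of its members. We obtain a $\Phi$-equivariant homomorphism
$a:\widehat G^0/\fc\to\C^r$, where $\Phi$ permutes the coordinates.

Choose $\varepsilon,\varepsilon'$ as in Lemma~\ref{lem:lattice}(2). Put
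$q=2r$, with $\varepsilon_k=\varepsilon$ for $k\leq r$ and
$\varepsilon_k=\varepsilon'$ for $k>r$. Let $O_k\subset\R$ be the ring
of integers of $\Q(\varepsilon_k)$, and let
$$
\Lambda'=\prod_{k=1}^q(\Z\log\varepsilon_k+2\pi i\Z)\subset\C^q .
$$
Let $\widehat G^0$ act on $\C^q=\C^r\oplus\C^r$ by the translations
$(a,a)$, and let $\Phi$ permute the coordinates of each half. In the
notation of Section~\ref{sec:transversal} we now have
$\widehat G\subset P$, so $\widehat G$ acts on $F$. The group $D$ lies
in $\Gamma$ and is normal in $R$, so it acts trivially.

\begin{lemma}\label{lem:free}
The finite group $\Delta/D$ acts freely on $F$.
\end{lemma}

\begin{proof}
Suppose $\delta g=g\gamma$, with $\delta\in\Delta$, $g\in R$ and
$\gamma\in\Gamma$. Then $s(\gamma)$ is conjugate to $s(\delta)$, and so
has eigenvalue $1$. The singular matrix $s(\gamma)-1$ belongs to the
division algebra $\mathbb D$, and must vanish. Hence $s(\delta)=1$ and
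$\delta\in D$.
\end{proof}

We write $\overline F=\Delta\backslash F$. It is a compact complex
manifold with universal cover $R^0$.

\subsection{An integral representation}

For an integer $N\geq1$ put
$$
U=W\oplus W/\fc\oplus\C^q\oplus\C^N,\qquad
\Xi=W_\Z\oplus W_\Z/D\oplus\bigoplus_{k=1}^qO_k\oplus\Z^N .
$$
Since $W_\Z\cap\fc=D$, the group $\Xi$ is a finitely generated subgroup
of $U$, in general not discrete. For $g\in R$ as in \eqref{eq:R}, with
linear part $g_*$, set
\begin{equation}\label{eq:rep}
g\cdot(w,w',u,z)=\bigl(g_*w,\ g_*w'+z_1g(0),\ e^t\,\varphi u,\ z\bigr),
\end{equation}
where $e^t$ multiplies the $k$-th coordinate by $e^{t_k}$. This is a
real linear action of $R$ on the subspace $\{z_1\in\R\}$, which
contains $\Xi$. For $g\in P$ the same formula defines a holomorphic
representation on all of $U$. Directly from \eqref{eq:rep} we have:
\begin{enumerate}
\item[(a)] for $\xi\in\Xi$ the map $g\mapsto g\xi$ is holomorphic on
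$R$, and each $g\Xi$ spans $U$ over $\C$;
\item[(b)] the pointwise stabilizer of $\Xi$ in $R$ is $\fc$, its
setwise stabilizer is $\fc\,\Gamma$, and $\Gamma\cap\fc=D$.
\end{enumerate}
Since $\varepsilon_k\equiv1\pmod 3$, the group $\Gamma$ preserves the
homomorphism
$$
\nu:\Xi\to\Z/3,\qquad \nu(w,w',u,z)=z_1+\sum_k\tr(u_k),
$$
where $\tr$ is the trace of the quadratic field.

Let $H\subset GL(U)$ be the Zariski closure of the image of
$\widehat G$. Its dimension does not depend on $N$, and we take $N$ so
large that $d=\dim U>\dim H+1$. The next lemma distinguishes the image
of $\widehat G$ from $H$. It is the reason for using two quadratic
fields.

\begin{lemma}\label{lem:integral}
Let $h\in\C^*H^0$ and $g\in R^0$. Suppose that $\eta=h^{-1}g$ maps $\Xi$
onto itself and that $\nu\circ\eta=\nu$. Then $h$ is the image of an
element of $\widehat G^0$.
\end{lemma}

\begin{proof}
Write $h=\kappa h_0$ with $h_0\in H^0$. On the coordinate $z$ the map
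$\eta$ is multiplication by $\kappa^{-1}$, so $\kappa=\pm1$. Evaluating
$\nu\circ\eta=\nu$ at $\xi_1=(0,0,0,e_1)$ gives $\kappa=1$.

Thus $h\in H^0$. It is given by \eqref{eq:rep}, for some
$(p,t)\in P^0/\fc=P_1/\fc\times\C^q$, except that $e^t$ is replaced by
some $\chi\in(\C^*)^q$. The equations $t_j=t_{r+j}$ and
$\chi_j=\chi_{r+j}$ hold on the image of $\widehat G^0$, and hence on
$H^0$. They identify $H^0$ with the Zariski closure in
Lemma~\ref{lem:exp}(2). So it suffices to prove that
$\omega_k=e^{t_k}/\chi_k$ equals $1$ for every $k$.

Let $\tau\in\C^q$ be the last component of $g(0)$. From
$\eta\xi_1\in\Xi$ we get $\tau-t\in\Lambda'$, so $e^{\tau_k-t_k}$ is a
power of $\varepsilon_k$. On the coordinate line containing $O_k$, the
map $\eta$ is multiplication by
$$
e^{\tau_k}/\chi_k=e^{\tau_k-t_k}\omega_k ,
$$
and it maps $O_k$ onto itself. Hence $\omega_k$ is a unit of $O_k$. Now
$\omega_j=\omega_{r+j}$ is a unit in two different quadratic fields, so
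it is $\pm1$. Evaluating $\nu\circ\eta=\nu$ at $1\in O_k$ gives
$2\omega_k\equiv2\pmod3$, and therefore $\omega_k=1$.
\end{proof}

\subsection{The torus bundle and its blow-up}

By Lemma~\ref{lem:maps}(1) we can choose an elliptic curve $E$, with
endomorphism ring $\Z$, such that no curve isogenous to $E$ maps
non-constantly to $F$. Every holomorphic map $E\to\overline F$ is then
constant. Let
$$
T=\Hom(\Xi^d,E),\qquad \Lie T=\Hom(\Xi^d,\C).
$$
The torus $T$ is a power of $E$. Maps defined on $\Xi$ or $U$ act
diagonally on $\Xi^d$ or $U^d$. Put
$$
Y=\Delta\backslash(R\times T)/\Gamma,\qquad
\delta\cdot(g,y)\cdot\gamma=(\delta g\gamma,\ y\circ\gamma).
$$
By (b), $D$ acts trivially on $T$. So by Lemma~\ref{lem:free}, $Y$ is a
compact connected complex manifold, and is a flat bundle over
$\overline F$ with fibre $T$. Left translation on $R$ defines a
holomorphic action of $G=\widehat G/\Delta$ on $Y$.

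The pullback of $Y$ to $R^0$ is $R^0\times T$. Its deck transformations
over $Y$ are the maps
\begin{equation}\label{eq:deck}
(g,y)\longmapsto(\delta g\gamma,\ y\circ\gamma),\qquad
\delta\in\Delta,\quad\gamma\in\Gamma,\quad\delta\gamma\in R^0 .
\end{equation}
The lifts of the elements of $G$ have the same form, with
$\delta\in\widehat G$. By (b), such a map determines $\gamma$, and then
$\delta$, modulo $D$. Hence $G$ acts effectively on $Y$.

Let $y_1\in T$ be the composite of the first projection $\Xi^d\to\Xi$,
the map $\nu$, and an embedding $\Z/3\subset E$. The points $0$ and
$y_1$ are fixed by $\Gamma$. They define disjoint $G$-invariant sections
$F_0,F_1\subset Y$, of codimension at least two.

Using a basis of $U$, identify $(U^d)^*=\Hom(U,\C^d)$ with $\End U$. For
$g\in R$ define
$$
j_g:\End U\longrightarrow\Lie T,\qquad j_g(m)=m\circ g|_{\Xi^d}.
$$
By (a), these linear maps are injective and depend holomorphically on
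$g$. For $\gamma\in\Gamma$ and $p\in P$ they satisfy
\begin{equation}\label{eq:j}
j_{g\gamma}(m)=j_g(m)\circ\gamma,\qquad j_{pg}(mp^{-1})=j_g(m).
\end{equation}
Let $\mathcal Z$ be the cone which Lemma~\ref{lem:cone} associates with
$H$. By \eqref{eq:j}, the cones $j_g(\mathcal Z)$ define a
$G$-invariant proper closed analytic subset $\Sigma$ of the
projectivized normal bundle of $F_0$.

Let $Y'$ be the blow-up of $Y$ along $F_0\cup F_1$. We regard $\Sigma$
as a reduced subspace of $Y'$, of codimension at least two. Every
compact reduced complex space has a canonical resolution, which is an
isomorphism over its smooth part and to which all its automorphisms
lift \cite[\S13]{BierMil}.

\begin{definition}\label{def:X}
The manifold $X$ is the canonical resolution of the blow-up of $Y'$
along $\Sigma$. It is compact and connected.
\end{definition}

\section{The automorphism group}\label{sec:aut}

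Let $\mathcal A\subset\Aut(Y)$ be the closed subgroup of automorphisms
which preserve each of $F_0$ and $F_1$, and whose differential preserves
$\Sigma$. It contains $G$.

\begin{lemma}\label{lem:descent}
Every automorphism of $X$ descends to $Y$. This defines an injective
holomorphic homomorphism $\Aut(X)\to\Aut(Y)$ with image $\mathcal A$.
\end{lemma}

\begin{proof}
Let $\varpi:X\to Y$ be the projection, and let $\phi\in\Aut(X)$. For a
coordinate ball $B\subset Y$, the set $B\setminus(F_0\cup F_1)$ is
simply connected. It is the complement of a proper analytic subset of
the manifold $\varpi^{-1}(B)$, which is therefore simply connected too.
On this manifold $\varpi\phi$ lifts to the universal cover
$R^0\times\Lie T$ of $Y$, a complex submanifold of a vector space. So
$\varpi\phi$ is constant on the fibres of $\varpi$, which are compact
and connected. The same holds for $\phi^{-1}$, and hence $\phi$
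descends to an automorphism of $Y$. The resulting action of $\Aut(X)$
on $Y$ is effective and continuous. It is holomorphic off
$F_0\cup F_1$, and hence everywhere.

The induced automorphism preserves $F_0\cup F_1$, the set over which
$\varpi$ has positive-dimensional fibres. So it lifts to $Y'$. For the
same reason its lift preserves $\Sigma$. As $\Sigma$ lies over $F_0$,
the two sections are not exchanged. Conversely, an element of
$\mathcal A$ lifts to both blow-ups and then to the canonical
resolution.
\end{proof}

\begin{theorem}\label{thm:main}
The group $\Aut(X)$ is isomorphic to $G$ as a complex Lie group, and it
acts with discrete stabilizers.
\end{theorem}

\begin{proof}
We prove that $\mathcal A=G$. Let $\phi\in\mathcal A$.

\smallskip\noindent
\emph{Step 1: lifting.} Every holomorphic map $T\to\overline F$ is
constant, so $\phi$ permutes the fibres of $Y\to\overline F$. Since it
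preserves $F_0$, it induces group isomorphisms between them. The group
automorphisms of $T$ form the discrete group $GL(\Xi^d)$, because $E$
has endomorphism ring $\Z$. Hence $\phi$ lifts to an automorphism
$$
\Psi(g,y)=(\tilde\phi(g),\ y\circ\eta)
$$
of $R^0\times T$, with $\eta\in GL(\Xi^d)$ independent of $g$. Since
$\phi$ preserves $F_1$, we have $y_1\circ\eta=y_1$.

\smallskip\noindent
\emph{Step 2: the algebraic equations.} The differential of $\Psi$
sends $j_g(\mathcal Z)$ onto $j_{\tilde\phi(g)}(\mathcal Z)$, and so it
does the same to their linear spans. By Lemma~\ref{lem:cone} there is a
holomorphic map $h:R^0\to\C^*H$ such that
$$
j_g(m)\circ\eta=j_{\tilde\phi(g)}\bigl(m\,h(g)^{-1}\bigr)
\qquad(m\in\End U).
$$
The map $\Psi$ normalizes the deck group \eqref{eq:deck}, in which
$\Gamma_0$ has finite index. By the first identity in \eqref{eq:j}, $h$
is invariant under $\Gamma_0\cap\Psi^{-1}\Gamma_0\Psi$. The quotient of
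$R^0$ by this group is compact, so $h$ is constant. Since $m$ ranges
over all linear forms on $U^d$, we obtain
\begin{equation}\label{eq:key}
g\circ\eta=h^{-1}\circ\tilde\phi(g)\quad\text{on }\Xi^d,
\qquad\text{for all }g\in R^0 .
\end{equation}

\smallskip\noindent
\emph{Step 3: the exponential equations.} Composing $\Psi$ with a lift
$(g,y)\mapsto(pg\gamma,y\circ\gamma)$, where $p\in\widehat G$, replaces
$h$ by $ph$. The image of $\widehat G$ meets every component of $H$, so
we may assume that $h\in\C^*H^0$.

Put $g_1=\tilde\phi(1)$. Taking $g=1$ in \eqref{eq:key} shows that
$\eta$ is the diagonal action of $h^{-1}g_1$. This map therefore sends
$\Xi$ onto itself, and it preserves $\nu$ by Step~1. By
Lemma~\ref{lem:integral}, $h$ is the image of an element of
$\widehat G^0$. After composing $\phi$ with another element of $G$, we
may assume that $h=1$.

\smallskip\noindent
\emph{Step 4: the centre.} Now $g_1$ preserves $\Xi$. By (b),
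$g_1\in\fc\,\gamma_1$ for some $\gamma_1\in\Gamma_0$, and $\eta$ is the
action of $\gamma_1$. Changing $\Psi$ by a deck transformation, we may
assume that $\eta=1$. Then \eqref{eq:key} and (b) give
$$
\Psi(g,y)=(f(g)\,g,\ y)
$$
for a holomorphic map $f:R^0\to\fc$.

Let $\gamma\in\Gamma_0$. Since $\Psi$ normalizes the deck group, there
are $\delta\in\Delta$ and $\gamma'\in\Gamma$ such that, for all $g$ and
$y$,
$$
\bigl(f(g\gamma)\,g\gamma,\ y\circ\gamma\bigr)
=\bigl(\delta f(g)\,g\gamma',\ y\circ\gamma'\bigr).
$$
The second coordinate gives $\gamma'\in D\gamma$. As $\fc$ is central
in $R^0$, the first then gives $\delta\in\Delta\cap\fc=D$ and
$f(g\gamma)-f(g)\in D$. So $f$ induces a holomorphic map $F\to C$. It
is constant by Lemma~\ref{lem:maps}(2), whose hypotheses hold by
Proposition~\ref{prop:affine}(4) and the choice of
$\varepsilon,\varepsilon'$. Hence $f$ is a constant in
$\fc\subset\widehat G$, and $\phi\in G$.

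\smallskip
Thus $G$ and $\Aut(X)$ both map bijectively, by holomorphic
homomorphisms, onto the closed subgroup $\mathcal A\subset\Aut(Y)$.
These Lie groups are second countable, so both maps are isomorphisms.
The stabilizers on $X$ are discrete because those on $\overline F$ are,
by Proposition~\ref{prop:F}.
\end{proof}

\section{Examples and a question}\label{sec:examples}

\begin{example}[Heisenberg groups]
In Section~\ref{sec:transversal} take $n=1$, $O=\Z[i]$, $V=\C$, $q=0$
and $\Phi=1$. Then $P$ is the complex Heisenberg group $\mathcal H$,
the Samelson group is non-abelian and nilpotent, and $F$ is a complex
nilmanifold of dimension four. For every lattice $\Lambda$ in the
centre, $\mathcal H/\Lambda$ acts effectively on the corresponding $F$.
Theorem~A realizes both $\mathcal H/\Lambda$ and $\mathcal H/\Z$ as
full automorphism groups. Neither group is linear, since the centre of
$\mathcal H$ acts unipotently in every representation.
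\end{example}

\begin{example}[Non-algebraic Lie algebras]
For $\theta\in\C\setminus\Q$ let $G_\theta=\C\ltimes\C^2$, with $t$
acting by $(e^t,e^{\theta t})$. Theorem~A gives a compact manifold whose
holomorphic vector fields have a basis $\xi,\xi_1,\xi_2$ with
$$
[\xi,\xi_1]=\xi_1,\qquad[\xi,\xi_2]=\theta\xi_2,\qquad[\xi_1,\xi_2]=0 .
$$
The groups in this example and the previous one are not linear
algebraic, and their abelianizations are vector groups. So they are not
extensions of compact tori by linear algebraic groups. By
\cite{Fujiki,Lieberman}, no compact manifold realizing them is
K\"ahler.
\end{example}

\begin{example}[Abelian varieties]
The square of an elliptic curve has infinitely many group
automorphisms. By \cite{LM} it is not the automorphism group of a
projective manifold. By Theorem~A it is the automorphism group of a
compact complex manifold.
\end{example}

The manifolds of Definition~\ref{def:X} have large dimension and
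infinite fundamental group, and the proof depends on the latter.

\begin{question}
Which connected complex Lie groups occur as $\Aut^0(X)$ for a simply
connected compact complex manifold $X$?
\end{question}

\section*{Declaration on the use of AI}
This paper, including its proofs, was written by an AI system.

\end{document}
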